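# Optimal model selection for linear contextual bandits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foster, Krishnamurthy and Luo (2019) asked whether a contextual bandit algorithm can attain regret $\tilde O(\sqrt{d_\star T})$ when the dimension $d_\star$ of the correct linear model is unknown. They also asked whether model selection is possible without an eigenvalue condition. We answer both questions affirmatively. With $K$ actions, a polynomial-time algorithm has regret $\tilde O(\sqrt{Kd_\star T})$ on every context sequence fixed in advance, and hence for i.i.d. contexts. The models may be non-nested and misspecified, and only the treatment effects need to be modelled. We also prove that model selection is impossible if the contexts may depend on the past. The algorithm turns an inequality between value loss and treatment-effect error, the error measure of Qian and Murphy, into a statistical test.

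## 1. Problem and results

### Setting

There are $K\ge2$ actions and $T\ge2$ rounds. The contexts $x_1,\dots,x_T$ are arbitrary but fixed in advance. The reward vectors $r_t\in[0,1]^K$ are independent, with means $\mu_t$. Conditioning on the contexts shows that this includes i.i.d. pairs $(x_t,r_t)$.

In round $t$ the learner sees $x_t$, plays $a_t$ and observes $r_t(a_t)$. Fix $a_t^*\in\arg\max_a\mu_t(a)$. The regret is
$$R_T=\sum_{t=1}^T\big(\mu_t(a_t^*)-\mu_t(a_t)\big).$$

The learner is given a number $W\ge1$ and $M$ feature maps. We write $\phi_t^m(a)=\phi^m(x_t,a)\in\mathbb R^{d_m}$ and assume $\|\phi_t^m(a)\|\le1$. Model $m$ is *realizable* if $\mu_t(a)=\langle\theta,\phi_t^m(a)\rangle$ for all $t,a$ and some $\|\theta\|\le W$. Let $d_\star$ be the smallest dimension of a realizable model.

If that model is known, the optimal regret is $\tilde\Theta(\sqrt{d_\star T})$ [4]. Foster, Krishnamurthy and Luo [7] left open whether this rate can be matched for all $d_\star$ simultaneously, with $K$ treated as a constant. They also left open whether their eigenvalue assumption can be removed. The problem was raised again in [8, 20].

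### Previous results

The table suppresses logarithms and the dependence on $K$.

| Source | Regret | Restrictions |
|---|---|---|
| Foster, Krishnamurthy, Luo [7] | $d_\star^{1/3}T^{2/3}$, or $T^{3/4}+\sqrt{d_\star T}$ | i.i.d. contexts, well-conditioned average covariance |
| Chatterji, Muthukumar, Bartlett [3] | $\sqrt{d_\star T}$ | two models, well-conditioned covariance for every action |
| Ghosh, Sankararaman, Ramchandran [10] | $\sqrt{d_\star T}$ plus an extra term | the extra term is polynomial in the largest dimension and in the inverse of the smallest nonzero coefficient |
| Pacchiano et al. [21]; Cutkosky, Das, Purohit [5] | $d_\star\sqrt T$ | no eigenvalue condition |
| Muthukumar, Krishnamurthy [20] | $d_\star^{1/6}T^{5/6}$ | two models, i.i.d. contexts, no eigenvalue condition |

Krishnamurthy, Propp and Athey [17] obtain costless model selection under additional conditions on the sequence of classes. Foster et al. [6] adapt to unknown misspecification of a single model.

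The analogous guarantee is impossible for general finite policy classes (Marinov and Zimmert [19]). It is also impossible for linear bandits with many actions (Zhu and Nowak [24]).

### New results

For $v\in\mathbb R^K$ let $\operatorname{osc}v=\max_av(a)-\min_av(a)$. Define
$$\Theta_m=\{\theta:\|\theta\|\le W,\ \operatorname{osc}\langle\theta,\phi_t^m\rangle\le2\text{ for all }t\},$$
$$\varepsilon_m^2=\min_{\theta\in\Theta_m}\frac1T\sum_{t=1}^T\big[\operatorname{osc}(\mu_t-\langle\theta,\phi_t^m\rangle)\big]^2 .$$
Thus $\varepsilon_m$ measures only the error in differences between actions. It is zero whenever $\mu_t(a)=b_t+\langle\theta,\phi_t^m(a)\rangle$ with $\|\theta\|\le W$, for arbitrary baselines $b_t$.

**Theorem 1.** Let $\delta\in(0,1)$ and $L=\log(eMTW/\delta)$. With probability at least $1-\delta$, the algorithm of Section 3 satisfies
$$R_T\le C\min_{m\le M}\Big\{L^2\sqrt{Kd_mT}+\sqrt K\,\varepsilon_mT\Big\},$$
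where $C$ is an absolute constant. In particular, $R_T\le CL^2\sqrt{Kd_\star T}$ if some model is realizable.

The dependence on $d_\star$ and $T$ is optimal up to logarithms. We do not claim that the exponent of $K$ is optimal.

The sub-Gaussian rewards and features of [7] cost only further logarithms. Clipping rewards at a polylogarithmic level changes their means by $O(1/T)$, which $\varepsilon_m$ absorbs. Rescaling the features by a high-probability bound on their norms changes only $W$.

The approximation term also gives adaptation to smoothness.

**Corollary 2.** Let $x_t\in[0,1]^p$ and $\mu_t(a)=b_t+F_a(x_t)$, where each $F_a$ lies in a Hölder ball of smoothness $\beta>0$. One algorithm, knowing neither $\beta$ nor the radius, has
$$\mathbb ER_T=O\big(T^{(\beta+p)/(2\beta+p)}\log^2T\big).$$
The constant depends on $K$, $p$, $\beta$ and the radius.

This is the minimax exponent for known $\beta$ without a margin condition [14, 23]. Gur, Momeni and Wager [12] showed that adaptation is in general impossible for the faster rates available under a margin condition, and restored it by assuming self-similarity. Corollary 2 needs no self-similarity.

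Finally, some restriction on how the contexts are chosen is necessary.

**Theorem 3.** For every $n\ge1$ there are two nested models with $K=2$, $d_1=2$, $d_2=2n+2$ and $W=\sqrt{d_2}$ with the following property. Allow $x_t$ to depend on past actions and rewards. For any algorithm, let $R^{(i)}$ be its worst-case expected regret when model $i$ is realizable. Then
$$R^{(2)}\ge\frac T{128}\min\Big\{1,\frac n{576\,R^{(1)}}\Big\}.$$

Thus $R^{(1)}=\tilde O(\sqrt T)$ forces $R^{(2)}=\tilde\Omega(\min\{T,d_2\sqrt T\})$. Taking $n=\lceil T^{1-\alpha/2}\rceil$ rules out every guarantee $\tilde O(d_\star^\alpha T^{1-\alpha})$ with $0<\alpha<1$. For a known model, regret $\tilde O(\sqrt{KdT})$ remains achievable against such contexts [9].

## 2. The idea

Qian and Murphy [22, Theorem 3.1 and Remark 4] consider a randomized trial in which every action has probability at least $q$. If every suboptimal action is worse by a margin $\Delta$, the greedy rule of a regression estimate satisfies
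$$\text{value loss}\ \le\ \frac4{q\Delta}\times\text{mean squared error of the treatment effect}.$$
The baseline does not enter. They point out that their resulting performance bounds involve unknown quantities.

Following them, we measure only the treatment-effect error. We use a similar inequality with the *estimated* margin in place of the true one, and we estimate its right side. Inverse gap weighting [1, 9] makes the product of probability and estimated margin about $\eta/K$, for a parameter $\eta$. The regret is then about $\eta T+K\mathcal E/\eta$, where $\mathcal E$ is the cumulative squared error.

Online regression gives $\mathcal E=\tilde O(d_\star)$ for any choice of $\eta$. The difficulty is to choose $\eta$.

Keep a guess $k$ for $\mathcal E$ and set $\eta=\sqrt{Kk/T}$. A quadratic statistic can detect an error exceeding $k$ by about $\sqrt{d_\star}$, and we then increase $k$. An error that escapes detection costs about
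$$K(k+\sqrt{d_\star})/\eta=\sqrt{KTk}+\sqrt{KTd_\star/k}.$$
This is of the desired order for every $1\le k\le d_\star$.

Quadratic statistics with $\sqrt d$ fluctuations appear in [16], and were combined with uniform exploration in [7]. Ours projects onto the features of all candidate actions, played or not. It can then overlook only $\tilde O(d_\star)$ rounds of high leverage, each costing at most one. This removes the eigenvalue condition.

We also use action centering [11], sample splitting to obtain independence [2], and online Newton steps with changing constraints [13, 18]. All the needed estimates are proved below.

## 3. The algorithm

Set
$$\Lambda=1+\lceil\log_2(1+2\sqrt T)\rceil,\qquad B=8\lceil16\log(2MT^2\Lambda/\delta)\rceil,$$
$$k_j=4^jB\Lambda,\qquad\eta_j=\sqrt{Kk_j/T}.$$
The algorithm runs in phases $j=0,1,\dots$ and uses $\eta=\eta_j$ in phase $j$.

Each round gets an independent label $\lambda_t$. It equals $0$ with probability $1/2$, and each of $1,\dots,B$ with probability $1/(2B)$. Rounds with label $0$ are *training rounds*. Rounds with label $b\ge1$ form *fold* $b$.

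### Choosing an action

The forecaster described below supplies $\hat f_t\in\mathbb R^K$ with $\operatorname{osc}\hat f_t\le2$. Let $\hat a_t$ be its first maximizer, and put
$$\Delta_t(a)=\hat f_t(\hat a_t)-\hat f_t(a)\in[0,2],\qquad\psi_t^m(a)=\phi_t^m(a)-\phi_t^m(\hat a_t).$$
For $a\ne\hat a_t$, define its *level* and its probability by
$$\ell_t(a)=\lceil\log_2(1+\Delta_t(a)/\eta)\rceil\in\{0,\dots,\Lambda-1\},\qquad q_t(a)=2^{-\ell_t(a)}/K.$$
Give the remaining probability to $\hat a_t$. For $a\neq\hat a_t$,
$$\eta2^{\ell_t(a)-1}\le\eta+\Delta_t(a),\qquad q_t(a)\Delta_t(a)\le\eta/K.\tag{1}$$

Draw $c_t\sim q_t$ and an independent fair sign $\sigma_t$. Play $c_t$ if $\sigma_t=1$, and $\hat a_t$ otherwise. Record
$$y_t=\sigma_t\big(2r_t(a_t)-1\big)\in[-1,1],\qquad u_t=y_t+\Delta_t(c_t)\in[-1,3].$$

### The forecaster

For each model, initialize $\bar\theta^m=0$, $H^m=W^{-2}I$ and $\pi_m=1/M$. In round $t$, let $\theta_t^m$ be the projection of $\bar\theta^m$, in the norm $\|\cdot\|_{H^m}$, onto the convex set $\{\theta:\operatorname{osc}\langle\theta,\phi_t^m\rangle\le2\}$. Output
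$$\hat f_t=\sum_m\pi_m\langle\theta_t^m,\phi_t^m\rangle.$$

After a training round, put $\psi=\psi_t^m(c_t)$ and $\zeta_t^m=\langle\theta_t^m,\psi\rangle-y_t$. Update, in this order,
$$H^m\leftarrow H^m+\psi\psi^\top,\qquad\bar\theta^m\leftarrow\theta_t^m-\zeta_t^m(H^m)^{-1}\psi,\qquad\pi_m\leftarrow\pi_me^{-(\zeta_t^m)^2/18},$$
and normalize $\pi$. Other rounds leave this state unchanged. The forecaster is never restarted.

### The test

Suppose the current phase began in round $s$ and round $t$ has just ended. For each level $\ell$ and fold $b$, let
$$I_{\ell,b}=\{(i,a):s\le i\le t,\ \lambda_i=b,\ a\ne\hat a_i,\ \ell_i(a)=\ell\}.$$
With $q=2^{-\ell}/K$, define $Y\in\mathbb R^{I_{\ell,b}}$ by
$$Y_{i,a}=\mathbf 1\{c_i=a\}\,u_i/\sqrt q .$$
For each model $m$, let $P$ be the orthogonal projection onto
$$\Big\{\big(\langle\theta,\psi_i^m(a)\rangle+\alpha\Delta_i(a)\big)_{(i,a)\in I_{\ell,b}}:\ \theta\in\mathbb R^{d_m},\ \alpha\in\mathbb R\Big\}.\tag{2}$$
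Let $D$ be the block-diagonal part of $P$, with one block for each round $i$. Compute
$$Q_{m,\ell,b}=Y^\top(P-D)Y,\qquad \hat E_{m,\ell}=\Big(\operatorname{med}_bQ_{m,\ell,b}-650\sqrt{d_m}\Big)_+ .$$
The median is the $(B/2)$-th smallest value, and an empty index set gives $Q=0$.

**End phase $j$ if $B\sum_\ell\hat E_{m,\ell}>k_j$ for some $m$.**

Each round requires only linear algebra and $M$ convex quadratic programs, all of polynomial size.

## 4. Proof of Theorem 1

Write $\lesssim$ for inequality up to an absolute constant. Fix a model $m$ minimizing the bound, and $\theta\in\Theta_m$ attaining $\varepsilon_m$. Both are nonrandom. Put $d=d_m$ and $\varepsilon=\varepsilon_m$, and define
$$\tau_t(a)=\mu_t(a)-\mu_t(\hat a_t),\qquad g_t(a)=\tau_t(a)+\Delta_t(a),\qquad e_t(a)=\tau_t(a)-\langle\theta,\psi_t^m(a)\rangle.$$
These are the treatment effect, the forecaster's error and the approximation error. Given the past and $c_t$, the variable $y_t$ has mean $\tau_t(c_t)$ and $u_t$ has mean $g_t(c_t)$. Also
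$$|g_t(a)|\le3,\qquad\sum_t\max_ae_t(a)^2\le T\varepsilon^2.\tag{3}$$

Let
$$\mathcal E=\sum_t\sum_aq_t(a)g_t(a)^2\le9T,\qquad z_t=\big(\tau_t(a_t^*)-\eta\big)_+\in[0,1],$$
where $\eta$ is the value in force in round $t$. Note that $z_t$, $g_t$, $q_t$ and $\ell_t$ are determined by the randomness of rounds before $t$.

We use a standard fact. Let $X_t\in[0,1]$ be adapted, with conditional means $\bar X_t$. Each of the inequalities
$$\sum\bar X_t\le2\sum X_t+2L',\qquad\sum X_t\le2\sum\bar X_t+L'\tag{4}$$
fails with probability at most $e^{-L'}$. Indeed, convexity gives $\mathbb Ee^{-X_t}\le e^{-\bar X_t/2}$ and $\mathbb Ee^{X_t}\le e^{2\bar X_t}$ conditionally on the past, and Markov's inequality applies.

Throughout, $L'=\log\big(2(T^2\Lambda B+3)/\delta\big)$. Thus $L',B,\Lambda\lesssim L$.

### 4.1 The regression error

**Lemma 4.** With probability at least $1-2e^{-L'}$, we have $\mathcal E\lesssim dL+T\varepsilon^2$.

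*Proof.* Consider one update of model $m$, from $(\bar\theta,H)$ to $(\bar\theta_+,H_+)$. Write $\zeta=\zeta_t^m$, so $|\zeta|\le3$. Expanding the square gives
$$\zeta^2-(\langle\theta,\psi\rangle-y_t)^2=\|\theta_t^m-\theta\|_H^2-\|\bar\theta_+-\theta\|_{H_+}^2+\zeta^2\psi^\top H_+^{-1}\psi .$$
Since $\theta$ lies in the set onto which we project, $\|\theta_t^m-\theta\|_H\le\|\bar\theta-\theta\|_H$. Moreover
$$\psi^\top H_+^{-1}\psi=1-\frac{\det H}{\det H_+}\le\log\frac{\det H_+}{\det H}.$$
Let $\sum'$ denote summation over training rounds. Telescoping gives
$${\sum}'\big[(\zeta_t^m)^2-(\langle\theta,\psi_t^m(c_t)\rangle-y_t)^2\big]\le1+9d\log(1+4TW^2).$$

The function $x\mapsto e^{-x^2/18}$ is concave on $[-3,3]$, and $\sum_{m'}\pi_{m'}\zeta_t^{m'}=-u_t$. Hence the normalizing constant in the update of $\pi$ is at most $e^{-u_t^2/18}$. The final weight of model $m$ is at most one, so $\sum'u_t^2\le\sum'(\zeta_t^m)^2+18\log M$.

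Put $\xi_t=y_t-\tau_t(c_t)$, and abbreviate $g=g_t(c_t)$ and $e=e_t(c_t)$. Then $u_t=\xi_t+g$ and $y_t-\langle\theta,\psi_t^m(c_t)\rangle=\xi_t+e$. The last two bounds give
$${\sum}'g^2\le{\sum}'e^2+2{\sum}'\xi_t(e-g)+O(dL).$$

Given the past, $\lambda_t$ and $c_t$, the variable $\xi_t$ is centered and lies in an interval of length 2. Hoeffding's lemma and Markov's inequality show that, with probability at least $1-\exp(-L')$,
$$2{\sum}'\xi_t(e-g)\le\tfrac14{\sum}'(e-g)^2+8L'\le\tfrac12{\sum}'(e^2+g^2)+8L'.$$
By (3), $\sum'g^2\lesssim dL+T\varepsilon^2$. Finally, (4) with $X_t=\mathbf 1\{\lambda_t=0\}g_t(c_t)^2/9$ gives $\mathcal E\le4\sum'g^2+36L'$. ∎

### 4.2 The comparison inequality

This resembles the Qian–Murphy inequality, with estimated margins.

**Lemma 5.** Let $S$ be a set of rounds in a phase with parameter $\eta$. Suppose that $a_i^*\ne\hat a_i$ and $\ell_i(a_i^*)=\ell$ for all $i\in S$. Put $q=2^{-\ell}/K$. If $U,V\ge0$ and
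$$q\sum_{i\in S}g_i(a_i^*)^2\le U+qV,$$
then $\sum_{i\in S}z_i\le KU/\eta+\sqrt{|S|V}$.

*Proof.* If $z_i>0$, then (1) gives
$$g_i(a_i^*)=z_i+\eta+\Delta_i(a_i^*)\ge z_i+\eta2^{\ell-1}.$$
So $g_i(a_i^*)^2\ge z_i^2+\eta2^\ell z_i$ for every $i\in S$. For nonempty $S$ and $Z=\sum_Sz_i$, Cauchy–Schwarz gives
$$qZ^2/|S|+\eta Z/K\le U+qV.$$
Thus $Z^2/|S|\le V$ or $\eta Z/K\le U$. ∎

### 4.3 Accuracy of the test

**Lemma 6.** Let $Y$ consist of independent blocks $Y_i$, with means $G_i$ and covariances $\Sigma_i\preceq9I$. Let $P$ be a fixed orthogonal projection of rank at most $d+1$, where $d\ge1$, and let $D$ be its block-diagonal part. Put
$$Q=Y^\top(P-D)Y,\qquad w=G^\top(I-D)G,\qquad v=\|(I-P)G\|^2.$$

(a) With probability at least $15/16$,
$$\tfrac12w-\tfrac32v-650\sqrt d\ \le\ Q\ \le\ \tfrac32\|G\|^2+650\sqrt d.\tag{5}$$

(b) After deleting at most $4d$ blocks, the remaining blocks satisfy $\sum_i\|G_i\|^2\le2w$.

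*Proof.* We have $0\preceq D\preceq I$ and $\operatorname{tr}D\le2d$. So at most $4d$ blocks $P_{ii}$ have an eigenvalue above $1/2$. Deleting them proves (b).

For (a), let $A=P-D$ and $N=Y-G$. The diagonal blocks of $A$ vanish, so $\mathbb EQ=G^\top AG=w-v$ and
$$Q-\mathbb EQ=2(AG)^\top N+2\sum_{i<i'}N_i^\top P_{ii'}N_{i'} .$$
By independence, the terms on the right are uncorrelated. We have
$$\|AG\|^2\le2\|(I-D)G\|^2+2v\le2(w+v),$$
$$\mathbb E(N_i^\top P_{ii'}N_{i'})^2=\operatorname{tr}(\Sigma_iP_{ii'}\Sigma_{i'}P_{ii'}^\top)\le81\|P_{ii'}\|_F^2 .$$
Since $\sum_{i<i'}\|P_{ii'}\|_F^2\le\frac12\|P\|_F^2\le d$, it follows that $\operatorname{Var}Q\le72(w+v)+324d$.

By Chebyshev's inequality, with probability at least $15/16$,
$$|Q-(w-v)|\le\sqrt{1152(w+v)}+72\sqrt d\le\tfrac12(w+v)+576+72\sqrt d .$$
Together with $w\le\|G\|^2$, this gives (5). ∎

For the algorithm's statistics, put
$$G=G_{\ell,b}=\big(\sqrt q\,g_i(a)\big)_{(i,a)\in I_{\ell,b}}.$$
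Call fold $b$ *accurate* for $(m',\ell)$ if $Q_{m',\ell,b}$ satisfies (5) with dimension $d_{m'}$.

**Lemma 7.** With probability at least $1-\delta/2$, after every round and for every $(m',\ell)$, at least $7B/8$ folds are accurate.

*Proof.* Generate $c_t$ from an independent uniform random variable. Let $\omega_t$ consist of that variable, $\sigma_t$ and $r_t$. All the $\omega_t$ and all the labels are independent.

Fix $s$. Define a *frozen run* using the same randomness. It follows the algorithm before round $s$. From round $s$ on, it keeps the value of $\eta$ in force in round $s$ and ignores the test.

Let $\mathcal G$ be generated by all the labels, by $\omega_i$ for $i<s$, and by $\omega_i$ for all training rounds $i\ge s$. The forecaster changes only in training rounds. By induction, $\hat f_i$ and $q_i$ in the frozen run are therefore $\mathcal G$-measurable for every $i\ge s$. So are the index sets, the projections and the vectors $G$ for every interval $[s,t]$.

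Given $\mathcal G$, the remaining $\omega_i$ are independent and have their original laws. Hence the blocks of $Y$ are independent, with $\mathbb E[Y_{i,a}\mid\mathcal G]=\sqrt q\,g_i(a)$. At most one coordinate of a block is nonzero. Its second-moment matrix is thus diagonal, with entries at most 9, and Lemma 6 applies.

Different folds use different rounds, so they are conditionally independent. By Hoeffding's inequality, more than $B/8$ of them are inaccurate with probability at most $e^{-B/128}$. A union bound over $(s,t,m',\ell)$ gives failure probability at most $T^2M\Lambda e^{-B/128}\le\delta/2$.

If an actual phase starts at $s$ and contains $t$, the actual run agrees with this frozen run through round $t$. This proves the lemma. ∎

### 4.4 The good event

For an interval $[s,t]$ and a level $\ell$, define
$$S_\ell=\{i\in[s,t]:a_i^*\ne\hat a_i,\ \ell_i(a_i^*)=\ell\},\qquad S_{\ell,b}=\{i\in S_\ell:\lambda_i=b\}.$$
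Let $Z_\ell$ and $Z_{\ell,b}$ be the sums of $z_i$ over these sets. Since $z_i=0$ when $a_i^*=\hat a_i$, we have $\sum_{i=s}^tz_i=\sum_\ell Z_\ell$.

Apply the first inequality of (4) to $X_i=z_i\mathbf 1\{i\in S_{\ell,b}\}$, for every $(s,t,\ell,b)$. This gives
$$Z_\ell\le4B\,(Z_{\ell,b}+L').\tag{6}$$
Let $\rho_t$ be the conditional expected regret of round $t$. The second inequality of (4) gives
$$R_T\le2\sum_t\rho_t+L'.\tag{7}$$

By the choice of $L'$, the conclusions of Lemmas 4 and 7, all instances of (6), and (7) hold together with probability at least $1-\delta$. The rest of the proof is deterministic on this event.

### 4.5 The guess never becomes too large

Suppose model $m'$ ends phase $j$. For each $\ell$, at least $3B/8$ folds are accurate and have $Q_{m',\ell,b}$ at least the median. By (5), each of them satisfies $\|G_{\ell,b}\|^2\ge\frac23\hat E_{m',\ell}$. Therefore
$$\mathcal E\ge\sum_{\ell,b}\|G_{\ell,b}\|^2\ge\frac B4\sum_\ell\hat E_{m',\ell}>\frac{k_j}4 .$$
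Let $J$ be the last phase. Then $k_J\le\max\{k_0,16\mathcal E\}$. Lemma 4 and the bound $\mathcal E\le9T$ give
$$k_J\lesssim L^2+dL+T\varepsilon^2,\qquad J+1\lesssim L.\tag{8}$$

### 4.6 Passing the test certifies small regret

Consider phase $j$ and discard its last round, which contributes at most 1 to $\sum z_i$. If any rounds remain, they form an interval $[s,t]$, and the test did not end the phase after round $t$. The statistics computed at that time therefore satisfy
$$B\sum_\ell\hat E_{m,\ell}\le k_j.\tag{9}$$

Fix a level $\ell$. Put $q=2^{-\ell}/K$, $h=650\sqrt d$ and
$$V_{\ell,b}=\sum_{(i,a)\in I_{\ell,b}}e_i(a)^2.$$
The vector with coordinates $g_i(a)-e_i(a)=\langle\theta,\psi_i^m(a)\rangle+\Delta_i(a)$ belongs to the subspace (2). Hence $v\le qV_{\ell,b}$ in Lemma 6.

At least $3B/8$ folds are accurate for $(m,\ell)$ and have $Q_{m,\ell,b}$ at most the median. For each such fold, (5) gives
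$$w\le2\hat E_{m,\ell}+4h+3qV_{\ell,b}.$$
Delete the at most $4d$ rounds in Lemma 6(b). Each has $z_i\le1$. On the rest of $S_{\ell,b}$ we have $q\sum g_i(a_i^*)^2\le2w$, so Lemma 5 gives
$$Z_{\ell,b}\le4d+\frac K{\eta_j}\big(4\hat E_{m,\ell}+8h\big)+\sqrt{6|S_{\ell,b}|V_{\ell,b}} .$$
Insert this in (6) and average over those folds:
$$Z_\ell\lesssim B(d+L)+\frac{KB}{\eta_j}\big(\hat E_{m,\ell}+\sqrt d\big)+\sum_{b=1}^B\sqrt{|S_{\ell,b}|V_{\ell,b}} .$$
Now sum over $\ell$, using (9) and $B\Lambda=k_0$:
$$\sum_{i\in\text{phase }j}z_i\lesssim k_0(d+L)+\sqrt{KTk_j}+2^{-j}\sqrt{KTk_0d}+\sum_{\ell,b}\sqrt{|S_{\ell,b}|V_{\ell,b}} .\tag{10}$$

As $(j,\ell,b)$ varies, the sets $S_{\ell,b}$ are disjoint, and so are the sets $I_{\ell,b}$. By Cauchy–Schwarz and (3), the last terms of (10) sum over all phases to at most $\sqrt{T\cdot KT\varepsilon^2}$. The two middle terms form geometric series. With (8) and $k_0\lesssim L^2$, we obtain
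$$\sum_tz_t\lesssim L^3(d+L)+L\sqrt{KdT}+\sqrt K\,\varepsilon T.\tag{11}$$

### 4.7 Conclusion

By (1) and Jensen's inequality,
$$\rho_t=\tau_t(a_t^*)+\tfrac12\sum_aq_t(a)\big(\Delta_t(a)-g_t(a)\big)\le z_t+\tfrac32\eta_J+\tfrac12\Big(\sum_aq_t(a)g_t(a)^2\Big)^{1/2}.$$
Hence
$$\sum_t\rho_t\le\sum_tz_t+\tfrac32\sqrt{KTk_J}+\tfrac12\sqrt{T\mathcal E}.$$
Combining this with (7), (8), (11) and Lemma 4 gives
$$R_T\lesssim L\sqrt{KdT}+\sqrt K\,\varepsilon T+L^3(d+L).$$
Since $R_T\le T$, the last term may be replaced by $\min\{T,L^3(d+L)\}\le L^2\sqrt{2dT}$. This proves Theorem 1. ∎

## 5. Proof of Corollary 2

Use one model for each pair of integers $0\le n,\nu\le\log_2T$. For each action, the model consists of the piecewise polynomials of degree at most $n$ on the dyadic grid of side $2^{-\nu}$. The features on a cell are the monomials centered at its corner, divided by the square root of their number. Take $W=T$ and $\delta=1/T$.

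Consider $n=\lceil\beta\rceil-1$ and $2^\nu\asymp T^{1/(2\beta+p)}$. This model has dimension $d=O(2^{\nu p})$. The Taylor polynomials of the $F_a$ have uniform error $O(2^{-\nu\beta})$, and their coefficient vector has norm $O(\sqrt d)$.

For large $T$, this vector lies in $\Theta_m$, so $\varepsilon_m=O(2^{-\nu\beta})$. Both $\sqrt{dT}$ and $\varepsilon_mT$ are then $O(T^{(\beta+p)/(2\beta+p)})$, and Theorem 1 applies. ∎

## 6. Proof of Theorem 3

The construction retires a part of the problem once it has been explored, as in [19]. It chooses contexts orthogonal to a posterior mean, a device also used by Jin [15] for a known model.

**The instances.** Contexts lie in the unit ball of $\mathbb R^{2n}$, viewed as $n$ blocks of two coordinates. With $\mathbf e_1,\mathbf e_2$ the standard basis of $\mathbb R^2$, let
$$\phi^1(x,a)=\mathbf e_a/\sqrt2,\qquad\phi^2(x,a)=\big(\mathbf e_a,\mathbf 1\{a=2\}x\big)/\sqrt2 .$$
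Given an algorithm, put $\gamma=\min\{1/8,\ n/(4608R^{(1)})\}$. Rewards are Bernoulli, with means
$$\mu(x,1)=\tfrac12+\gamma,\qquad\mu(x,2)=\tfrac12+\langle\vartheta,x\rangle.$$

In the *null instance*, $\vartheta=0$ and model 1 is realizable. In the *mixture*, the blocks $\vartheta_1,\dots,\vartheta_n$ are independent and uniform on
$$\mathcal V=\{\pm3\gamma\mathbf e_1,\ \pm3\gamma\mathbf e_2\}.$$
Each of these instances is realizable in model 2, with parameter norm at most $\sqrt{2n+2}$.

**The contexts.** The following rule is used in every instance. Maintain probability vectors $p_1,\dots,p_n$ on $\mathcal V$, initially uniform. Block $j$ is *retired* once some entry of $p_j$ is below $1/8$.

If all blocks are retired, present $x_t=0$. Otherwise take the first unretired block $j$, and present a unit vector $x_t$ in that block orthogonal to $\sum_vp_j(v)v$. If the learner then plays action 2 and observes $r$, update
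$$p_j(v)\leftarrow p_j(v)\big(1+2(2r-1)\langle v,x_t\rangle\big).\tag{12}$$

By orthogonality, $p_j$ remains a probability vector. Under the mixture, (12) is Bayes' rule, so the posterior of $\vartheta$ is always $\prod_jp_j$. Consequently, given the history, action 2 has a Bernoulli$(1/2)$ reward. The whole history therefore has *the same law* under the mixture as under the null instance.

**Retiring all blocks is expensive.** Let $N_2$ be the number of plays of action 2. In the null instance, $\gamma\,\mathbb EN_2\le R^{(1)}$.

Each $p_j$ is a martingale. An update (12) has squared Euclidean length at most $36\gamma^2$. So after round $T$,
$$\mathbb E\sum_j\big\|p_j-(\tfrac14,\tfrac14,\tfrac14,\tfrac14)\big\|^2\le36\gamma^2\,\mathbb EN_2\le36\gamma R^{(1)}.$$
Each retired block contributes at least $1/64$ to the sum. By Markov's inequality, all blocks are retired with probability at most $2304\,\gamma R^{(1)}/n\le1/2$.

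**An unretired block causes regret.** Under the mixture, condition on a history in which the current block is unretired. Some $v\in\mathcal V$ satisfies $\langle v,x_t\rangle\ge3\gamma/\sqrt2\ge2\gamma$, and it has posterior probability at least $1/8$. So action 1 has conditional expected regret at least $\gamma/8$. Action 2 has conditional expected regret at least $\gamma$, since its posterior mean reward is $1/2$.

In every round, some block is unretired with probability at least $1/2$. The expected regret under the mixture is thus at least $T\gamma/16$. Hence $R^{(2)}\ge T\gamma/16$, which is the stated bound. ∎

## References

1. N. Abe, P. Long. Associative reinforcement learning using linear probabilistic concepts. ICML 1999.
2. P. Auer. Using confidence bounds for exploitation-exploration trade-offs. JMLR, 2002.
3. N. Chatterji, V. Muthukumar, P. Bartlett. OSOM: a simultaneously optimal algorithm for multi-armed and linear contextual bandits. AISTATS 2020.
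4. W. Chu, L. Li, L. Reyzin, R. Schapire. Contextual bandits with linear payoff functions. AISTATS 2011.
5. A. Cutkosky, A. Das, M. Purohit. Upper confidence bounds for combining stochastic bandits. arXiv:2012.13115.
6. D. Foster, C. Gentile, M. Mohri, J. Zimmert. Adapting to misspecification in contextual bandits. arXiv:2107.05745.
7. D. Foster, A. Krishnamurthy, H. Luo. Model selection for contextual bandits. NeurIPS 2019; arXiv:1906.00531.
8. D. Foster, A. Krishnamurthy, H. Luo. Open problem: model selection for contextual bandits. COLT 2020; arXiv:2006.10940.
9. D. Foster, A. Rakhlin. Beyond UCB: optimal and efficient contextual bandits with regression oracles. ICML 2020.
10. A. Ghosh, A. Sankararaman, K. Ramchandran. Problem-complexity adaptive model selection for stochastic linear bandits. arXiv:2006.02612.
11. K. Greenewald, A. Tewari, P. Klasnja, S. Murphy. Action centered contextual bandits. arXiv:1711.03596.
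12. Y. Gur, A. Momeni, S. Wager. Smoothness-adaptive contextual bandits. arXiv:1910.09714.
13. E. Hazan, A. Agarwal, S. Kale. Logarithmic regret algorithms for online convex optimization. Machine Learning, 2007.
14. Y. Hu, N. Kallus, X. Mao. Smooth contextual bandits. arXiv:1909.02553.
15. T. Jin. Nearly minimax-optimal regret for linear contextual bandits with arbitrary adaptive action sets. arXiv:2609.15170.
16. W. Kong, G. Valiant. Estimating learnability in the sublinear data regime. NeurIPS 2018.
17. S. K. Krishnamurthy, A. Propp, S. Athey. Towards costless model selection in contextual bandits. arXiv:2106.06483.
18. H. Luo, A. Agarwal, N. Cesa-Bianchi, J. Langford. Efficient second order online learning by sketching. NeurIPS 2016.
19. T. Marinov, J. Zimmert. The Pareto frontier of model selection for general contextual bandits. NeurIPS 2021; arXiv:2110.13282.
20. V. Muthukumar, A. Krishnamurthy. Universal and data-adaptive algorithms for model selection in linear contextual bandits. ICML 2022; arXiv:2111.04688.
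21. A. Pacchiano et al. Model selection in contextual stochastic bandit problems. arXiv:2003.01704.
22. M. Qian, S. Murphy. Performance guarantees for individualized treatment rules. Annals of Statistics 39 (2011), 1180–1210.
23. P. Rigollet, A. Zeevi. Nonparametric bandits with covariates. arXiv:1003.1630.
24. Y. Zhu, R. Nowak. Pareto optimal model selection in linear bandits. AISTATS 2022.
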